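\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\rc}[1]{\langle #1\rangle}
\newcommand{\para}[1]{\paragraph{#1.}}

\title{Orbit-finite systems of polynomial equations and inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider infinite systems of polynomial constraints whose variables are indexed by tuples of rationals, and which are finite up to order-preserving renaming. With pairs as indices, Hilbert's Basis Theorem already fails and ideal membership is undecidable. We show that the geometric questions remain decidable in every arity. First, membership in the radical of an orbit-finitely generated ideal is decidable over every computable field. Second, and this is our main result, it is decidable whether an orbit-finite system of polynomial equations and inequalities has a solution in a real closed field. The proof shows that a solvable system has a solution given by semialgebraic functions of auxiliary variables, which are subject to monomial inequalities only. As an application, Erd\H{o}s--Szekeres-type statements are decidable in every dimension, which was left open by Bukh and Matou\v{s}ek.
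\end{abstract}

\section{Introduction}

By Hilbert's Nullstellensatz, a polynomial vanishes on the zeros of an ideal exactly when it lies in the radical of that ideal. With finitely many variables this can be tested using Gr\"obner bases. Tarski's theorem goes further, and decides whether a finite system of polynomial equations and inequalities has a real solution.

We extend both decision procedures to infinite systems with symmetry. The setting is as follows:
\begin{itemize}
\item Variables are indexed by tuples of \emph{atoms}, that is, of elements of the rational order.
\item Automorphisms of the order act on constraints by renaming indices.
\item Systems are \emph{orbit-finite}: they consist of all renamings of finitely many constraints. Solutions are not required to have any symmetry.
\end{itemize}
We call a system \emph{solvable} if it has a solution in some real closed field. By compactness, this means that each of its finite subsystems has a real solution.

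\begin{example}\label{ex:intro}
Take variables $x(a,b)$, for atoms $a<b$, and the constraints
\[
x(a,b)\cdot x(b,c)=x(a,c), \qquad x(a,b)>2 \qquad (a<b<c).
\]
No solution gives the same value to all variables. Still, the system is solvable: put $x(a,b)=t(b)/t(a)$, where $t$ grows fast enough. After adding the constraints $x(a,b)<100$ it becomes unsolvable, although its restriction to any seven atoms has a real solution.
\end{example}

Unsolvability is always witnessed by a finite subsystem. The difficulty is to find a finite witness of solvability. For equations, Ghosh and Lasota \cite{GL24} use an equivariant Gr\"obner basis. They also prove that Hilbert's Basis Theorem requires the domain of variables to be well structured, and that the Cartesian square of the rational order is not. Ghosh and Lopez \cite{GLo} prove that ideal membership is undecidable once the variables can encode an infinite path, which is the typical situation when the indices are pairs. Thus matrices, graphs and tensors with entries indexed by atoms lie beyond these methods.

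\para{Contribution}
We show that the geometric problems need no well quasi order. Radical membership is decidable for variables of any arity, over any computable field (Theorem~\ref{thm:rad}). Our main result is that solvability of orbit-finite systems of polynomial equations \emph{and inequalities} is decidable, again in any arity (Theorem~\ref{thm:main}). It rests on a structure theorem: every solvable system has a solution that is algebraic over a group of monomials (Theorem~\ref{thm:mon}).

As an application we decide Erd\H{o}s--Szekeres-type statements about sequences in $\R^d$ (Theorem~\ref{thm:es}). Bukh and Matou\v{s}ek \cite{BM14} did this for $d=1$ and left higher dimensions open. We are not aware of a later solution.

Our algorithms run two searches in parallel, and we give no complexity bound. The results cover the rational order and domains interpretable in it. We do not know whether they extend to other atoms, such as the Rado graph.

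\para{Structure of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:blocks} contain the definitions and the combinatorial tool used throughout. Section~\ref{sec:rad} treats equations. Sections~\ref{sec:mon} and~\ref{sec:decid} treat inequalities: the former proves that special solutions exist, and the latter turns them into finite witnesses. Sections~\ref{sec:es} and~\ref{sec:conf} contain applications.

\para{Related research}
Ramsey \cite{Ram} proved his theorem in order to decide whether a universal sentence has arbitrarily large models. In our terms this is the case of Boolean variables. Ramsey's method also decides orbit-finite constraint problems whose values range over a finite set \cite{KKOT}, or over a structure of finite signature definable from atoms \cite{BPT,KLOT}. Those arguments rely on there being finitely many types of tuples of values, which fails for a field. Linear equations and inequalities with atoms are studied in \cite{GHL22,GHL25}, where one looks for finitely supported solutions, and linear algebra over Ramsey structures in \cite{Ev}. For the algebraic geometry of symmetric ideals we refer to \cite{Dr}.

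Several of our ideas have classical sources. We start from indiscernibles \cite{EM}. The description of an array by independent data attached to subsets of its indices is modelled on the Aldous--Hoover--Kallenberg representation \cite{Kal}, and the argument of Section~\ref{sec:rad} is a concrete version of Shelah's independent systems \cite[Chapter~XII]{Sh}. Section~\ref{sec:mon} uses immediate extensions \cite{Kap}, and can be read as an equivariant analogue of the approximation of arbitrary places by simple ones \cite{KP}. Rapidly growing sequences serve as witnesses already in \cite{BM14}. The main new step is Lemma~\ref{lem:indep}, which allows infinitely many variables to be approximated at once.

\section{Preliminaries}\label{sec:prelim}

We write $\A=(\Q,<)$ for the set of atoms, $\Aut$ for its automorphism group, and $\Aut_Z$ for the pointwise stabiliser of a finite set $Z$ of atoms. We put $[n]=\{1,\dots,n\}$.

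An action of $\Aut$, or of some $\Aut_Y$, on a set is \emph{nominal} if every element is fixed by some $\Aut_Z$. Such a set $Z$ is a \emph{support} of the element. In a nominal field, ordered field or vector space, the group acts by automorphisms. A \emph{family of arity $k$} in a nominal set is an equivariant map $A\mapsto x(A)$ defined on the $k$-element sets of atoms.

A \emph{gap} is a partition of $\A$ into a nonempty lower part without a maximum and a nonempty upper part without a minimum. Atoms and gaps together are linearly ordered, and both kinds are dense. Every increasing bijection between finite sets of atoms and gaps that preserves their kind is induced by an automorphism of $\A$.

\para{Systems}
Fix arities $k_1,\dots,k_m\le n$, and the set of variables
\[
X=\{x_i(A)\mid 1\le i\le m,\ A\subseteq\A,\ |A|=k_i\}.
\]
Let $\Phi$ be a Boolean combination of polynomial equations and inequalities with integer coefficients, in the variables $x_i(A)$ with $A\subseteq[n]$. The \emph{system} presented by $\Phi$ consists of all renamings of $\Phi$ by elements of $\Aut$. An assignment in which every $x_i$ is a family is called \emph{equivariant}. It is a solution as soon as it satisfies $\Phi$.

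We study the following two problems, where $\F$ is a fixed computable field.
\begin{description}
\item[\textsc{Radical-memb}$(\F)$:] \ \\
\textbf{Input:} a polynomial $f\in\F[X]$ and a finite set $G\subseteq\F[X]$.\\
\textbf{Question:} is $f$ in the radical of the ideal generated by all renamings of $G$?
\item[\textsc{Real-solv}:] \ \\
\textbf{Input:} a formula $\Phi$ as above.\\
\textbf{Question:} is the system presented by $\Phi$ solvable?
\end{description}

\begin{remark}\label{rem:const}
This format loses no generality. Every orbit of a nominal set is isomorphic to the set of $k$-element sets of atoms, for some $k$ \cite{BKL}, and finitely many constraints may be conjoined. So the format covers variables indexed by tuples over the equality domain, and over Cartesian or lexicographic powers of the rational order.

It also covers systems that mention a finite set $Z$ of atoms as constants. Identify each interval of $\A\setminus Z$ with $\A$, and let $\Aut$ act on all these intervals simultaneously. Tuples of each length still form finitely many orbits. Hence a system that is orbit-finite for $\Aut_Z$ becomes, effectively, a system of the above form.
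\end{remark}

\para{Real closed fields}
We use the following standard facts, see e.g.~\cite{vdD,Mar}. The theory of real closed fields is complete and decidable, and it eliminates quantifiers. Let $N$ be a real closed subfield of a real closed field.
\begin{itemize}
\item A satisfiable formula with parameters in $N$ has a solution in $N$.
\item The real closure $N\rc{x}$ of $N(x)$ consists of the values at the tuple $x$ of the semialgebraic functions defined over $N$.
\item Write $x\equiv_N y$ if the tuples $x$ and $y$ have the same \emph{type} over $N$, that is, satisfy the same formulas with parameters in $N$. For single elements this means that they compare in the same way with every element of $N$.
\item Semialgebraic functions of one variable are piecewise differentiable, and the mean value theorem holds for them.
\end{itemize}

\begin{lemma}\label{lem:ramsey}
(a) A solvable system has an equivariant solution in a nominal real closed field $K\supseteq\R$, where $\Aut$ fixes $\R$ pointwise.

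(b) A proper equivariant ideal of $\F[X]$ has an equivariant zero in a nominal field $K\supseteq\F$, where $\Aut$ fixes $\F$ pointwise.
\end{lemma}
\begin{proof}
For (a), take the axioms of real closed fields containing $\R$ and the constraints of the system. Add the equivalences $\varphi\leftrightarrow\sigma(\varphi)$, for all $\sigma\in\Aut$ and all quantifier-free formulas $\varphi$ over $\R$ in the variables $X$.

Finitely many of these statements can always be satisfied. Indeed, take a real solution on a large finite set of atoms, colour its subsets by the truth values of the relevant formulas $\varphi$, and apply Ramsey's theorem. By compactness, all the statements can be satisfied together. Then $\Aut$ acts on the ordered field generated over $\R$ by the solution. The action extends uniquely to the real closure, and it is nominal.

Part (b) is proved in the same way with field extensions of $\F$, starting from a zero of the ideal in some extension.
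\end{proof}

\section{Blocks}\label{sec:blocks}

We give each atom a private supply of auxiliary atoms. Let $Q$ be another copy of the rational order. The lexicographic product $(\{-\infty\}\cup Q\cup\{+\infty\})\times\Q$ is isomorphic to $\A$, and we identify the two. The sets $B_i=\{i\}\times\Q$ are called \emph{blocks}. Each block has a \emph{left end} and a \emph{right end}, except that $B_{-\infty}$ has only a right end and $B_{+\infty}$ only a left one. These ends are pairwise distinct gaps. For finite $S\subseteq Q$ put
\[
B_S=B_{-\infty}\cup B_{+\infty}\cup\bigcup_{s\in S}B_s .
\]
For a nominal set $V$, let $V_S$ be the set of elements that have a support inside $B_S$.

Automorphisms of $Q$ act on $\A$ through the first coordinate, and we call them \emph{outer}. An outer automorphism that fixes $S$ pointwise acts trivially on $V_S$. Thus the outer action makes $V$ a nominal set over the atoms $Q$.

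A \emph{block family} of arity $k$ assigns to each $k$-element set $A\subseteq Q$ an element $x(A)\in V_A$, compatibly with outer automorphisms. Every element of $V_A$ extends to a unique block family. If $x$ is a family, then $A\mapsto x(A\times\{0\})$ is a block family. So an equivariant solution yields a solution by block families, with variables now indexed by subsets of $Q$.

\para{Retractions}
Compare subsets of $Q$ of equal size lexicographically, as increasing sequences. We write $T\lhd S$ if $|T|<|S|$, or if $|T|=|S|$ and $T$ is lexicographically \emph{larger} than $S$. This is a linear order that extends strict inclusion.

\begin{lemma}[Right retraction]\label{lem:retr}
Let $S\subseteq Q$ and $Z\subseteq\A$ be finite. There is $\rho\in\Aut$ such that:
\begin{enumerate}
\item $\rho$ fixes $Z\cap B_S$ pointwise, and fixes the right ends of the blocks of $B_S$;
\item $\rho(Z)\subseteq B_S$;
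\item for every $T\lhd S$ there is $T'$ with $T\cap S\subseteq T'\subsetneq S$ and $\rho(Z\cap B_T)\subseteq B_{T'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\in Q$, let $i^+$ be the least element of $S\cup\{+\infty\}$ with $i^+\ge i$. For each $i\in Q\setminus S$, move the atoms of $Z\cap B_i$ into $B_{i^+}$, to the left of $Z\cap B_{i^+}$, keeping their order. No atom crosses a right end of a block of $B_S$. So this map extends to an automorphism with properties 1 and 2.

For property 3, put $T'=\{t^+\mid t\in T\}\cap S$. Suppose that $T'=S$ and $|T|\le|S|$. Then $|T|=|S|$, and the $j$th element of $T$ is at most the $j$th element of $S$, for every $j$. This contradicts $T\lhd S$.
\end{proof}

We call $\rho$ a \emph{right retraction onto $S$}. We apply it to finitely many given elements, always choosing $Z$ to contain their supports. It then fixes the given elements of $V_S$, and maps all given elements into $V_S$. It maps the given elements of $V_T$, for $T\lhd S$, into some $V_{T'}$ with $T'\subsetneq S$.

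\emph{Left retractions} are defined symmetrically. They fix left ends, and property 3 holds for the sets $T$ that have fewer elements than $S$, or equally many and are lexicographically smaller.

\begin{lemma}[Splitting]\label{lem:split}
Let $S\subseteq Q$ and $Z\subseteq B_S$ be finite, and let $V$ be a $\Q$-vector space with a nominal action of $\Aut_Z$. Let $H$ be the group of outer automorphisms that fix $S$ pointwise.
\begin{enumerate}
\item $V$ has a basis that is a disjoint union of sets $E_T\subseteq V_T$, for finite $T\supseteq S$, with $\sigma(E_T)=E_{\sigma(T)}$ for $\sigma\in H$. For $A\supseteq S$, the space $V_A$ is spanned by the sets $E_T$ with $T\subseteq A$.
\item Every equivariant linear surjection $V'\to V$ of such spaces has an $H$-equivariant linear section.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_{<T}$ be the sum of the spaces $V_{T'}$ with $S\subseteq T'\subsetneq T$. For one $T$ in each $H$-orbit, choose a basis $E_T$ of a complement of $V_{<T}$ in $V_T$, and transport it by $H$. This is well defined, since the stabiliser of $T$ acts trivially on $V_T$. The spanning property follows by induction on $|A|$.

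Suppose that $\sum_T v_T=0$, where $v_T$ is in the span of $E_T$ and not all $v_T$ vanish. Take the $\lhd$-largest $T$ with $v_T\ne0$, and apply a right retraction onto $T$ that fixes $Z$. It fixes $v_T$ and maps the other terms into $V_{<T}$. So $v_T\in V_{<T}$, a contradiction.

For the second part, take $e\in E_T$ and any preimage of $e$ in $V'$. A retraction onto $T$ turns it into a preimage in $V'_T$. Choose such preimages for one $T$ in each orbit, transport them by $H$, and extend linearly.
\end{proof}

\section{Decidability of radical membership}\label{sec:rad}

\begin{theorem}\label{thm:rad}
\textsc{Radical-memb}$(\F)$ is decidable for every computable field $\F$.
\end{theorem}

A polynomial $f$ is in the radical of an ideal exactly when the ideal and $1-zf$ generate $1$, where $z$ is a new variable. By Remark~\ref{rem:const}, it therefore suffices to decide whether $1\in\mathcal I$, where $\mathcal I$ is generated by the renamings of a finite set $G$. We may assume that $G$ uses only atoms from $[n]$. The condition $1\in\mathcal I$ is semi-decidable, so we need finite witnesses for $1\notin\mathcal I$.

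\para{Towers}
A \emph{tower} is a list of symbols $y_1,\dots,y_p$ of arities $r_1\le\dots\le r_p\le n$, which includes $x_1,\dots,x_m$. Each symbol is declared \emph{free} or \emph{bound}. A bound symbol $y_i$ comes with a monic polynomial $P_i$ of positive degree in $y_i([r_i])$. Its coefficients involve only variables $y_j(T)$ with $j<i$ and $T\subseteq[r_i]$. They are polynomials in the bound variables, over the field of rational functions in the free ones.

Start with the field of rational functions over $\F$ in all free variables, and adjoin the bound variables as roots of the renamings of the $P_i$. The resulting ring $R$ is nonzero, since the $P_i$ are monic. Let $R_n$ be built in the same way from the variables with indices in $[n]$.

The tower \emph{solves} $G$ if every element of $G$ vanishes in $R_n$. This can be checked by division with remainder. If it holds, then by symmetry all of $\mathcal I$ vanishes in $R$, so $1\notin\mathcal I$. Theorem~\ref{thm:rad} thus follows from the converse.

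\begin{lemma}
If $1\notin\mathcal I$, then some tower solves $G$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ramsey}(b), $\mathcal I$ has a zero given by block families in a nominal field $K$. Let $L_S$ be the field generated over $\F$ by the $K_T$ with $T\subsetneq S$. Let $L'_S$ be the field generated by the $K_T$ with $T\lhd S$.

The fields $K_S$ and $L'_S$ are linearly disjoint over $L_S$. Indeed, a right retraction onto $S$ turns a nontrivial $L'_S$-linear relation between elements of $K_S$ into a nontrivial $L_S$-linear relation between the same elements.

Begin with the list $x_1,\dots,x_m$, and do the following for $r=n,n-1,\dots,0$. Order the block families of arity $r$ in the list. Declare such a family $y$ free if $y([r])$ is transcendental over the field generated by $L_{[r]}$ and the values at $[r]$ of the preceding families of arity $r$. Otherwise declare it bound, and take the minimal polynomial of $y([r])$ over that field. This polynomial involves finitely many elements of fields $K_T$ with $T\subsetneq[r]$. Add their block families to the list. They have arity less than $r$, so the process ends with a finite list.

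Now adjoin the elements $y(S)$, for $S\subseteq[n]$, one by one, taking the sets $S$ in the order $\lhd$. By linear disjointness, each free element is transcendental over all earlier elements, and each bound element keeps its minimal polynomial. So the minimal polynomials can be written in the form required of a tower, and $R_n$ is isomorphic to the subfield of $K$ generated by these elements. The polynomials of $G$ vanish there.
\end{proof}

\section{Monomial solutions}\label{sec:mon}

A tower says nothing about the order. To handle inequalities we must also describe how the free variables compare with algebraic functions of each other. In a given solution this can take infinitely much information, as with a transcendental power series. We show that one can always change the solution so that this does not happen.

Let $K\supseteq\R$ be a real closed field. Write $x\prec y$ if $|x|<c|y|$ for all real $c>0$. For nonzero $x,y$, write $x\asymp y$ if neither $x\prec y$ nor $y\prec x$. A \emph{monomial group} is a multiplicative subgroup $\M\subseteq K_{>0}$ that contains exactly one element of each $\asymp$-class. It is an ordered $\Q$-vector space, written multiplicatively. If $x\asymp m\in\M$, then $x-cm\prec m$ for some $c\in\R$, because $\R$ is complete.

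\begin{theorem}\label{thm:mon}
For every solvable system there are a nominal real closed field $K\supseteq\R$, an equivariant monomial group $\M\subseteq K$, and a solution by block families in which each $x_i(A)$ is algebraic over $\R(\M\cap K_A)$.
\end{theorem}

The rest of this section proves the theorem.

\para{The monomial group}
Take $K$ from Lemma~\ref{lem:ramsey}(a). The map $K_{>0}\to K_{>0}/{\asymp}$ is an equivariant surjection of $\Q$-vector spaces. By Lemma~\ref{lem:split} with $S=\emptyset$, it has a section that commutes with outer automorphisms. The image of this section is a monomial group $\M$.

Replace the action on $K$ by the outer action, and rename the atoms $Q$ to $\A$. We now have a nominal real closed field $K$ with an equivariant solution and an equivariant monomial group. We fix these, and divide the new atoms into blocks once more.

For finite $A\subseteq Q$ and $r\ge0$, let $K^r_A$ be the real closure in $K$ of the field generated by
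\[
\R,\qquad \M\cap K_A,\qquad K_T\quad(T\subseteq A,\ |T|<r).
\]
Let $K^r$ be the union of the fields $K^r_A$ over all $A$. Note that $K^r_A\subseteq K_A$ and $\M\subseteq K^r$. Our solution satisfies $x_i(A)\in K_A=K^{n+1}_A$. We shall lower the superscript to $0$.

\para{Types as cosets}
The first lemma uses the fact that, in the language of valuations, $K_S$ is an immediate extension of $K^0_S$.

\begin{lemma}\label{lem:coset}
Let $N$ be real closed with $K^0_S\subseteq N\subseteq K_S$, and let $u\in K_S\setminus N$. In any real closed extension of $K$, the elements that have the type of $u$ over $N$ form the coset $u+I$ of the convex additive subgroup
\[
I=\{e\mid e\prec u-h\text{ for all }h\in N\}.
\]
\end{lemma}
\begin{proof}
If $e\in I$, then $u+e-h$ and $u-h$ have the same sign for all $h\in N$. Conversely, let $u'\equiv_N u$ and $h\in N$. Take $m\in\M$ with $m\asymp u-h$. Since $\M$ is equivariant, every support of $u-h$ supports $m$, so $m\in N$. Choose $c\in\R$ with $u-h-cm\prec m$. This relation is a conjunction of inequalities over $N$, so it also holds for $u'$. Subtracting gives $u'-u\prec m$.
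\end{proof}

\para{Dependence on gaps}
The subgroup $I$ need not have a finite support, because $N$ is defined in terms of whole blocks. We show that it depends on at most one end of one block. Recall that the convex subgroups of $K$ are linearly ordered by inclusion.

\begin{lemma}\label{lem:gap}
Let $\mathcal O$ be an $\Aut_Z$-orbit of tuples of gaps $\beta=(\beta_1<\dots<\beta_q)$. Let $\beta\mapsto I(\beta)$ be an $\Aut_Z$-equivariant map from $\mathcal O$ to convex subgroups of $K$. Either this map is constant, or there is an index $k$ such that $I(\beta)$ is determined by $\beta_k$, and changes whenever $\beta_k$ alone is changed.
\end{lemma}
In the second case we call $\beta_k$ the \emph{essential gap} of $I(\beta)$.
\begin{proof}
The orbit consists of all increasing tuples of gaps with a prescribed position relative to $Z$. Fix $k$. All pairs of tuples in $\mathcal O$ that differ only by an increase of the $k$th gap are conjugate under $\Aut_Z$. So such a move always preserves $I$, always enlarges it strictly, or always shrinks it strictly. In the last two cases call $k$ \emph{active}, and call a move of the $k$th gap in the enlarging direction a \emph{$k$-move}.

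Suppose that $k\ne l$ are both active. Consider triples $(\beta,\gamma,\delta)$, where $\gamma$ arises from $\beta$ by a $k$-move, $\delta$ arises from $\beta$ by an $l$-move, and the closed intervals swept by the two moves are disjoint. All such triples are conjugate.

Choose any $\gamma$, and then $e\in I(\gamma)\setminus I(\beta)$. Let $Z'$ be a finite support of $e$. Choose the $l$-move so short that it crosses no atom of $Z'$ and avoids the interval swept by the $k$-move. Some automorphism fixing $Z\cup Z'$ maps $\beta$ to $\delta$, so $e\notin I(\delta)$. Hence $I(\delta)\subsetneq I(\gamma)$ for this triple, and therefore for all triples. Exchanging the roles of $k$ and $l$ gives the opposite strict inclusion, a contradiction.

So at most one index is active. Finally, any two tuples in $\mathcal O$ can be moved to their coordinatewise minimum by lowering one gap at a time, from left to right. A gap on which they agree is never moved.
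\end{proof}

\para{Independence}
We come to the main step.

\begin{lemma}\label{lem:indep}
Let $\mathcal S$ be a finite set of $r$-element subsets of $Q$. For $S\in\mathcal S$, let $y_S$ be a finite tuple in $K_S$, and let $y'_S$ be a tuple in a real closed extension $\U$ of $K$. If $y'_S\equiv_{K^r_S}y_S$ for every $S\in\mathcal S$, then
\[
(y'_S)_{S\in\mathcal S}\ \equiv_{K^r}\ (y_S)_{S\in\mathcal S}.
\]
\end{lemma}
\begin{proof}
Enlarging $\U$, we may assume that finite tuples of the same type over a subfield of $K$ are conjugate under an automorphism of $\U$ over that subfield. Take a counterexample in which the total length of $y=(y_S)_S$ is least, and discard the empty tuples. Let $u_S$ be the last entry of $y_S$, and put
\[
N_S=K^r_S\rc{y_S\text{ without }u_S},\qquad M_S=K^r\rc{y\text{ without }u_S}.
\]
Let $C_S\subseteq\U$ be the convex set of elements that have the type of $u_S$ over $N_S$.

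\begin{claim}\label{cl:fill}
For every $S\in\mathcal S$, the set $C_S$ is infinite and contains an element $g_S\in M_S$.
\end{claim}
By minimality, $y$ and $y'$ have the same type over $K^r$ once the position of $u_S$ is deleted. After applying an automorphism over $K^r$, we may assume that $y'$ differs from $y$ only at that position, where it has an entry $u'$. Then $u'\in C_S$, but $u'\not\equiv_{M_S}u_S$. So $u'\neq u_S$, and the closed interval between them contains an element of $M_S$. This interval lies in $C_S$, which proves the claim.

\smallskip
In particular $u_S\notin N_S$. By Lemma~\ref{lem:coset} we have $C_S=u_S+I_S$, where $I_S$ is the convex subgroup of $\U$ defined there.

\begin{claim}\label{cl:tie}
For all $S,T\in\mathcal S$ there is $m\in\M$ with $I_T=m\cdot I_S$.
\end{claim}
Let $S\ne T$ and $M=K^r\rc{y\text{ without }u_S,u_T}$. By minimality, the lemma holds for $y$ with $u_T$ deleted. So all elements of $C_S$ have the same type over $M$, and $C_S$ is the set of realisations of this type. The same is true of $C_T$.

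Since $g_T\in M\rc{u_S}$, we have $g_T=f(u_S)$ for a semialgebraic function $f$ defined over $M$. Applying automorphisms over $M$ gives $f(C_S)=C_T$. Both sets are infinite, so $f$ is differentiable and not constant on $C_S$. Hence $f'(u_S)\ne0$.

Take $m\in\M$ with $m\asymp f'(u_S)$. As $m\in K^r\subseteq M$, this relation is part of the type of $u_S$ over $M$. So $f'\asymp m$ on all of $C_S$. By the mean value theorem,
\[
f(u_S+e)-g_T\ \asymp\ m\cdot e\qquad\text{for all nonzero }e\in I_S .
\]
As $e$ ranges over $I_S$, the left-hand side ranges over $C_T-g_T=I_T$. This proves the claim.

\smallskip
We now apply Lemma~\ref{lem:gap}. Let $Z_S\subseteq B_S$ be a finite support of $y_S$, and let $\beta^S$ be the tuple of the $2r+2$ ends of the blocks of $B_S$. Every $\beta$ in the $\Aut_{Z_S}$-orbit of $\beta^S$ delimits two unbounded and $r$ bounded intervals. Use these intervals in place of the blocks in the definitions of $K^r_S$, of $N_S$ and of $I_S\cap K$. This gives a convex subgroup $I_S(\beta)$ of $K$, with $I_S(\beta^S)=I_S\cap K$. The map $\beta\mapsto I_S(\beta)$ is $\Aut_{Z_S}$-equivariant, because $\M$ is equivariant. So $I_S\cap K$ has at most one essential gap.

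\begin{claim}\label{cl:same}
Either none of the groups $I_S\cap K$, for $S\in\mathcal S$, has an essential gap, or they all have the same one.
\end{claim}
Suppose that a gap $\alpha$ is essential for $S$ but not for $T$. Let $m$ be as in Claim~\ref{cl:tie}. Choose $\sigma\in\Aut$ that moves $\alpha$, but fixes $Z_S$, $Z_T$, a support of $m$, and all other gaps of $\beta^S$ and $\beta^T$. Then $\sigma$ preserves $m$ and $I_T\cap K$, but not $I_S\cap K$. This contradicts Claim~\ref{cl:tie}.

\smallskip
Suppose first that there is no essential gap, or that the common one is the right end of a block. Let $S$ be the $\lhd$-largest member of $\mathcal S$. The element $g_S$ is algebraic over finitely many elements of the following kinds:
\begin{itemize}
\item reals, and entries of $y_S$ other than $u_S$;
\item elements of $\M$;
\item elements of fields $K_T$ with $|T|<r$, and entries of $y_T$ with $T\in\mathcal S\setminus\{S\}$.
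\end{itemize}
Apply to them a right retraction $\rho$ onto $S$ that fixes $Z_S$. It fixes the elements of the first kind. It maps those of the second kind into $\M\cap K_S$, and those of the third kind into fields $K_{T'}$ with $T'\subsetneq S$. Therefore $h=\rho(g_S)$ lies in $N_S$.

On the other hand, $\rho$ fixes the right ends of the blocks of $B_S$, so it preserves $I_S\cap K$. By Claim~\ref{cl:fill} we have $u_S-g_S\in I_S$, and hence
\[
u_S-h=\rho(u_S-g_S)\in I_S .
\]
By the definition of $I_S$, this says that $u_S-h\prec u_S-h$, which is impossible.

By Claim~\ref{cl:same}, the only remaining case is that the common essential gap is a left end. Then we take for $S$ the lexicographically largest member of $\mathcal S$, and obtain the same contradiction with a left retraction.
\end{proof}

\para{Proof of Theorem~\ref{thm:mon}}
Let $0\le r\le n$, and suppose that there is a solution by block families with $x_i(A)\in K^{r+1}_A$. We construct one with values in $K^r_A$. We can write
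\begin{equation}\label{eq:param}
x_i(A)=f_i\bigl(\,(y(S))_{S\subseteq A,\,|S|=r}\,,\ z_i(A)\bigr).
\end{equation}
Here $f_i$ is a total semialgebraic function defined over $\Q$, $y$ is a tuple of block families of arity $r$, and $z_i$ is a tuple of block families with values $z_i(A)$ in $K^r_A$.

Substituting \eqref{eq:param} into $\Phi$ gives a formula $\psi$ over $K^r$, which is satisfied by the tuples $y(S)$ for $r$-element sets $S\subseteq[n]$. By Lemma~\ref{lem:indep} and compactness, there are formulas $\theta_S$ over $K^r_S$, each satisfied by $y(S)$, whose conjunction implies $\psi$.

Transport every $\theta_S$ from $S$ to $[r]$ by an outer automorphism. The conjunction of the resulting formulas has parameters in $K^r_{[r]}$, and is satisfied by $y([r])$. So it has a solution in $K^r_{[r]}$. Let $y'$ be the tuple of block families determined by this solution. Then $y'(S)$ satisfies $\theta_S$ for every $S$.

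Replace $y$ by $y'$ in \eqref{eq:param}. The new block families take their values in the fields $K^r_A$. They satisfy $\Phi$, and hence the whole system. Applying this step for $r=n,\dots,0$ proves the theorem. \qed

\section{Decidability of real solvability}\label{sec:decid}

\begin{theorem}\label{thm:main}
\textsc{Real-solv} is decidable.
\end{theorem}

After Theorem~\ref{thm:mon}, it remains to describe finitely how monomials compare. Taking logarithms makes this a linear problem.

\para{Triangular witnesses}
Let $Y$ be an orbit-finite set of variables. Let $\Lambda$ be an equivariant orbit-finite set of linear forms in these variables, with integer coefficients. A \emph{triangular witness} for $\Lambda$ consists of
\begin{itemize}
\item an equivariant total preorder $\sqsubseteq$ on $\Lambda$, and
\item vectors $w_\ell\in\R^Y$, for $\ell\in\Lambda$, such that $w_\ell(y)$ depends only on the orbit of the pair $(\ell,y)$,
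\end{itemize}
such that for all $\ell,\ell'\in\Lambda$:
\begin{equation}\label{eq:tri}
\ell'(w_\ell)=0\ \text{ if }\ell'\text{ is strictly below }\ell,\qquad
\ell'(w_\ell)>0\ \text{ if }\ell'\text{ is equivalent to }\ell .
\end{equation}

\begin{lemma}\label{lem:tri}
It is decidable whether $\Lambda$ has a triangular witness. If it has one, then any finitely many forms from $\Lambda$ are simultaneously positive at some real point.
\end{lemma}
\begin{proof}
The set $\Lambda^2$ has finitely many orbits, so there are finitely many equivariant relations on $\Lambda$. Whether one of them is a total preorder is checked on the orbits of $\Lambda^3$. For a fixed preorder, \eqref{eq:tri} is a finite linear system, with one unknown for each orbit of $\Lambda\times Y$.

Given finitely many forms, let $\ell_1,\dots,\ell_q$ represent their equivalence classes in increasing order. Put $w=\sum_i N^i w_{\ell_i}$. If $\ell'$ is equivalent to $\ell_i$, then $\ell'(w)$ is a polynomial in $N$ of degree $i$ with positive leading coefficient. So $w$ is as required for large $N$.
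\end{proof}

\begin{definition}\label{def:scheme}
A \emph{monomial scheme} for $\Phi$ consists of:
\begin{itemize}
\item finitely many new symbols $t_j$ of arities at most $n$; we write $t|A$ for the tuple of variables $t_j(T)$ with $T\subseteq A$;
\item total semialgebraic functions $f_1,\dots,f_m$ defined over $\Q$;
\item Laurent monomials $\mu_1,\dots,\mu_p$ in $t|[n]$.
\end{itemize}
Let $\Psi(c,t)$ be obtained from $\Phi$ by substituting $f_i(c,t|A)$ for $x_i(A)$, where $c$ is a tuple of parameters. Let $\Lambda$ be the set of all renamings of $\log\mu_1,\dots,\log\mu_p$, seen as linear forms in the variables $\log t_j(T)$. The scheme is \emph{valid} if $\Lambda$ has a triangular witness and the following sentence holds in $\R$:
\begin{equation}\label{eq:valid}
\exists c\ \exists C>1\ \forall t>0:\quad \mu_1(t)>C\wedge\dots\wedge\mu_p(t)>C\ \Longrightarrow\ \Psi(c,t).
\end{equation}
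\end{definition}

For the system of Example~\ref{ex:intro}, one unary symbol $t$ suffices. The function and the monomial are both $t(2)/t(1)$. Order the forms $\log t(b)-\log t(a)$ by $b$. For the vector attached to such a form, take the indicator vector of $b$.

\begin{lemma}[Soundness]\label{lem:sound}
A system that has a valid monomial scheme is solvable.
\end{lemma}
\begin{proof}
Fix $c$ and $C$ as in \eqref{eq:valid}, and consider finitely many renamings of $\Phi$. By Lemma~\ref{lem:tri}, the corresponding renamings of the forms $\log\mu_l$ are all positive at some real point $w$. For $t=\exp(Nw)$ with $N$ large, the corresponding monomials exceed $C$. Then $x_i(A)=f_i(c,t|A)$ satisfies the chosen renamings of $\Phi$.
\end{proof}

\begin{lemma}[Completeness]\label{lem:compl}
A solvable system has a valid monomial scheme.
\end{lemma}
\begin{proof}
Take $K$, $\M$ and the solution from Theorem~\ref{thm:mon}. Apply Lemma~\ref{lem:split} to $\M$, with $S=\emptyset$. It gives a basis of $\M$ made of block families, such that $\M\cap K_A$ is spanned by their values at subsets of $A$. So there are finitely many of these families $t_j$, a real tuple $c$, and semialgebraic functions $f_i$ over $\Q$, such that
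\[
x_i(A)=f_i(c,t|A).
\]

By quantifier elimination, $\Psi(c,t)$ is equivalent, for this $c$, to a Boolean combination of sign conditions on finitely many nonzero real polynomials in $t|[n]$. The elements $t_j(T)$ are multiplicatively independent. So each of these polynomials has a unique monomial of largest value in $\M$, which we call \emph{dominant}. Let $\mu_1,\dots,\mu_p$ be the ratios of the dominant monomial to the other monomials of the same polynomial.

There is a real $C>1$ such that, whenever $t>0$ and all $\mu_l(t)>C$, every polynomial has the sign of its dominant coefficient. This holds in every real closed extension of $\R$, so $\Psi(c,t)$ has the same truth value at all such points. Our point is one of them, since an element of $\M$ above $1$ exceeds every real. This proves \eqref{eq:valid}.

It remains to find a triangular witness. Each $\ell\in\Lambda$ is the logarithm of a Laurent monomial. Let $m_\ell\in\M$ be the value of that monomial, so that $m_\ell>1$. Put $\ell'\sqsubseteq\ell$ if $m_{\ell'}\le m_\ell^N$ for some integer $N$. This is a total preorder, and it is preserved by outer automorphisms.

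Choose one form $\ell$ in each orbit. Let $S\subseteq Q$ be the set of indices that occur in $\ell$, and let $Z\subseteq B_S$ be a finite support of $m_\ell$. Put
\[
W=\{m\in\M\mid m_\ell^{-N}\le m\le m_\ell^N\text{ for some }N\},\qquad
\lambda(m)=\sup\{q\in\Q\mid m_\ell^q\le m\}\quad(m\in W).
\]
The subspace $W$ and the $\Q$-linear map $\lambda:W\to\R$ are $\Aut_Z$-invariant. Apply Lemma~\ref{lem:split} to the surjection $\M\to\M/W$. It yields a linear projection $\pi:\M\to W$ that commutes with the outer automorphisms fixing $S$ pointwise.

Let $w_\ell$ assign $\lambda(\pi(t_j(T)))$ to the variable $\log t_j(T)$. This vector is invariant under the stabiliser of $\ell$, so we can transport it along the orbit of $\ell$. If $\ell'\sqsubseteq\ell$, then $m_{\ell'}\in W$ and $\ell'(w_\ell)=\lambda(m_{\ell'})$. This number is positive if $\ell\sqsubseteq\ell'$, and zero otherwise. So \eqref{eq:tri} holds.
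\end{proof}

\para{Proof of Theorem~\ref{thm:main}}
Run two searches in parallel. The first enumerates finite subsystems, and stops when one has no real solution. The second enumerates monomial schemes, and stops when one is valid. Both tests are effective, by Tarski's theorem and Lemma~\ref{lem:tri}. By Lemmas~\ref{lem:sound} and~\ref{lem:compl}, exactly one of the searches stops. \qed

\section{Application: Erd\H{o}s--Szekeres-type statements}\label{sec:es}

Let $\Phi_1,\dots,\Phi_q$ be semialgebraic predicates on $k$-tuples of points of $\R^d$, defined over $\Q$. Following \cite{BM14}, this set of predicates is \emph{Erd\H{o}s--Szekeres} if, for every $n$, every long enough sequence in $\R^d$ has a subsequence of length $n$ on which a single $\Phi_i$ holds for all increasing $k$-tuples. The classical example is $\{x_1<x_2,\ x_1\ge x_2\}$.

\begin{theorem}\label{thm:es}
There is an algorithm which, given $d$ and a finite set of semialgebraic predicates on points of $\R^d$, decides whether the set is Erd\H{o}s--Szekeres.
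\end{theorem}
\begin{proof}
Let $x(a)$ be a tuple of $d$ variables of arity $1$. Consider the system
\[
\bigwedge_{i=1}^q\neg\,\Phi_i\bigl(x(a_1),\dots,x(a_k)\bigr)\qquad(a_1<\dots<a_k).
\]
If it is solvable, there are arbitrarily long sequences in which no increasing $k$-tuple satisfies any $\Phi_i$. So the set is not Erd\H{o}s--Szekeres.

Otherwise, for some $n_0$ there is no such sequence of length $n_0$. Colour each increasing $k$-tuple of a given sequence by the least $i$ for which it satisfies $\Phi_i$, or by $0$ if there is none. By Ramsey's theorem, a long enough sequence has a monochromatic subsequence of length $\max(n,n_0)$. Its colour is not $0$, so the set is Erd\H{o}s--Szekeres. Theorem~\ref{thm:main} tells the two cases apart.
\end{proof}

The same proof works for arrays in place of sequences, that is, when points of $\R^d$ are attached to the edges of an ordered complete graph or hypergraph.

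\section{Application: configurations and entailment}\label{sec:conf}

Many extremal questions ask how large a configuration with a prescribed local behaviour can be. For instance, how many unit cylinders in $\R^3$ can touch pairwise? For which $N$ can the complete graph on $N$ vertices be drawn in the plane with $b$ bends per edge and all crossings at right angles? The second question needs variables of arity $2$ for the positions of the bends. Each of these questions asks for which $N$ the restriction of a system to $N$ atoms has a real solution.

\begin{corollary}
Given a system, one can compute the supremum, finite or infinite, of the numbers $N$ for which its restriction to $N$ atoms has a real solution.
\end{corollary}
\begin{proof}
The supremum is infinite exactly when the system is solvable. If it is not solvable, test $N=1,2,\dots$ using Tarski's theorem.
\end{proof}

Finally, solution sets can be compared.

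\begin{corollary}
It is decidable whether every solution of one system, in every real closed field, is a solution of another. It is also decidable whether two orbit-finitely generated equivariant ideals of $\F[X]$ have the same radical.
\end{corollary}
\begin{proof}
Let the second system be presented by $\Phi'$. By symmetry, the first system implies the second exactly when it becomes unsolvable after the single constraint $\neg\Phi'$ is added. This constraint mentions the atoms $[n]$ as constants, so Remark~\ref{rem:const} and Theorem~\ref{thm:main} apply. For ideals, apply Theorem~\ref{thm:rad} to one generator from each orbit.
\end{proof}

\end{document}
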